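\documentclass{amsart}
\usepackage[all]{xy}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
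\newcommand{\one}{\mathbf{1}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\NChow}{\mathrm{NChow}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}

\begin{document}

\title[Noncommutative motives which are not finite dimensional]{Noncommutative motives which are\\ not finite dimensional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a field of characteristic zero which is not algebraic over $\bbQ$, for instance $k=\bbC$. We construct a smooth proper dg category over $k$ whose rational noncommutative motive is not finite dimensional in the sense of Kimura and O'Sullivan, and whose K\"unneth projectors on periodic cyclic homology are not algebraic. This disproves the noncommutative finite dimensionality conjecture and the noncommutative standard conjecture of type $C$. Over $\overline{\bbQ}$, we show that the first of these conjectures implies the Bloch--Beilinson conjecture for zero-cycles on all regular surfaces. The main tool is a theorem which produces a smooth proper $\bbZ$-graded dg category out of two smooth dg categories with a common $2$-periodic quotient.
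\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Finite dimensionality}
An object of a $\bbQ$-linear idempotent complete tensor category is {\em finite dimensional} if it splits as $M_+\oplus M_-$, where some exterior power of $M_+$ and some symmetric power of $M_-$ vanish. Kimura \cite{Kimura} and O'Sullivan conjectured that all Chow motives have this property. Their conjecture implies the sign conjecture, a weak form of Grothendieck's standard conjecture of type $C$: the projections onto the even and the odd cohomology of a smooth projective variety are induced by algebraic cycles. Both conjectures are open.

\subsection*{Noncommutative motives}
Let $k$ be a field of characteristic zero. In Kontsevich's approach to noncommutative geometry, the role of smooth projective varieties is played by smooth proper dg categories. Such a category $\cA$ has a motive $U(\cA)_\bbQ$ in an idempotent complete rigid tensor category $\NChow(k)_\bbQ$, where
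$$\Hom(U(\cA)_\bbQ,U(\cB)_\bbQ)=K_0(\cA^\op\otimes\cB)_\bbQ\,.$$
Periodic cyclic homology $HP$ is a tensor functor from $\NChow(k)_\bbQ$ to super vector spaces \cite{MT}. The two conjectures have the following noncommutative versions, for which we refer to Marcolli--Tabuada \cite{MT,MTsurvey}.

\smallskip
\noindent{\bf Conjecture $KS_{NC}(\cA)$:} {\it the motive $U(\cA)_\bbQ$ is finite dimensional.}

\smallskip
\noindent{\bf Conjecture $C_{NC}(\cA)$:} {\it some element of $K_0(\cA^\op\otimes\cA)_\bbQ$ acts as $+1$ on $HP_0(\cA)$ and as $-1$ on $HP_1(\cA)$.}

\smallskip
Since $HP$ is a tensor functor, $KS_{NC}(\cA)$ implies $C_{NC}(\cA)$. The second conjecture is one of the hypotheses under which the motivic Galois groups of \cite{MT} are constructed.

\subsection*{Motivation}
Tabuada and Van den Bergh \cite{TV} proved that a sheaf of Azumaya algebras has the same rational motive as its underlying scheme, and reduced the rational motives of finite dimensional algebras of finite global dimension to those of fields. Semi-orthogonal decompositions produce only direct sums. For all the dg categories obtained by these means, the noncommutative conjectures therefore follow from the commutative ones. This raises the following question: {\it does the rational motive of every smooth proper dg category split into an even and an odd part?}

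We show that the answer is negative, even modulo homological equivalence.

\section{Statement of results}

Our main result is the following.

\begin{theorem}\label{thm:main}
Let $k$ be a field of characteristic zero which is not algebraic over $\bbQ$. There is a smooth proper dg category $\cT$ over $k$ for which both $C_{NC}(\cT)$ and $KS_{NC}(\cT)$ are false.
\end{theorem}

The obstruction to the splitting is a zero-cycle on a surface. Recall that a smooth projective geometrically connected surface $S$ is {\em regular} if $H^1(S,\cO_S)=0$.

\begin{theorem}\label{thm:cycles}
Let $k$ be a field of characteristic zero, $S$ a regular surface over $k$, and $p,q\in S(k)$ two distinct points. There is a smooth proper dg category $\cT(S,p,q)$ with the following property. If $KS_{NC}(\perf(S))$ and $C_{NC}(\cT(S,p,q))$ hold, then $[p]=[q]$ in $CH_0(S)_\bbQ$.
\end{theorem}

The category $\cT(S,p,q)$ is obtained from a general gluing procedure. Given a smooth proper dg category $\cX$, put $\cX[u^{\pm1}]:=\cX\otimes k[u,u^{-1}]$, with $u$ of cohomological degree $2$.

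\begin{definition}\label{def:filling}
A {\em positive filling} of $\cX[u^{\pm1}]$ is a smooth dg category $\cW$ with a generator, together with a functor $\rho\colon\cW\to\cX[u^{\pm1}]$ whose image generates the target, such that for all objects $a,b\in\cW$:
\begin{itemize}
\item[(i)] the spaces $H^i\cW(a,b)$ are finite dimensional, and vanish for $i\ll0$;
\item[(ii)] the map induced by $\rho$ on $H^i\cW(a,b)$ is bijective for $i\gg0$.
\end{itemize}
A {\em negative filling} is defined by exchanging $i\ll0$ and $i\gg0$.
\end{definition}

\begin{theorem}\label{thm:gluing}
Let $\cW_+$ be a positive and $\cW_-$ a negative filling of $\cF:=\cX[u^{\pm1}]$. Then the homotopy fiber product $\cW_+\times_\cF\cW_-$ is smooth and proper, and every localizing invariant preserves this fiber product.
\end{theorem}

The fillings $\cX\otimes k[u]$ and $\cX\otimes k[u^{-1}]$ glue to a graded projective line over $\cX$. We use instead two fillings whose Grothendieck groups, taken together, miss a part of that of $\cX$. The negative one exists because the shift $[2]$ is a product of commutators of autoequivalences of the square of an elliptic curve.

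\subsection*{Related work}
The mechanism which destroys finite dimensionality is due to O'Sullivan, who observed that a {\em mixed} motive need not be finite dimensional; see Mazza \cite{Mazza}. Our contribution is to produce this phenomenon in the motive of a category which is both smooth and proper.

Informally, $\cT(S,p,q)$ is the Fukaya category of a closed surface of high genus with coefficients in a local system of categories, in the sense proposed by Kontsevich and by Kapranov--Schechtman \cite{KS}. The gluing of Fukaya categories of closed surfaces along cylinders goes back to Seidel \cite{Seidel} and Pascaleff--Sibilla \cite{PS}, and the shape of the motive is suggested by Dyckerhoff's computation \cite{Dyckerhoff} for surfaces with boundary. Our proofs use none of these results and no symplectic geometry.

\begin{remark}
Theorem~\ref{thm:main} has no consequence for the commutative conjectures. We also leave open the noncommutative conjectures over $\overline{\bbQ}$, and the weaker conjecture that every noncommutative motive is killed by some Schur functor.
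\end{remark}

\section{Applications}

\subsection*{Kummer surfaces}
We first deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:cycles}. Let $S$ be the Kummer surface of an abelian surface over $\bbQ$. It is regular. Its Chow motive is finite dimensional, because $S$ is dominated by a blow-up of an abelian surface \cite{Kimura}. By \cite{Chow}, $KS_{NC}(\perf(S))$ therefore holds over every extension of $\bbQ$.

Since $p_g(S)=1$, the group of zero-cycles of degree zero on $S$ is rationally nonzero over $\bbC$ by Mumford \cite{Mumford}, and already over $\overline{\bbQ(t)}$ by Green--Griffiths--Paranjape \cite{GGP}. Rational Chow groups inject under field extensions. Hence, if $k$ is not algebraic over $\bbQ$, there are a finite extension $l/k$ and points $p,q\in S(l)$ with $[p]\neq[q]$ in $CH_0(S_l)_\bbQ$. By Theorem~\ref{thm:cycles}, conjecture $C_{NC}$ fails for $\cT:=\cT(S_l,p,q)$ over $l$.

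Now regard $\cT$ as a smooth proper dg category over $k$. The $l$-linear category $\cT$ is a direct factor of $\cT\otimes_kl$, and $C_{NC}$ is inherited by scalar extensions and by direct factors. Thus $C_{NC}(\cT)$ fails over $k$, and so does $KS_{NC}(\cT)$. This proves Theorem~\ref{thm:main}.

\subsection*{Surfaces over number fields}
Bloch and Beilinson predict that $CH_0(S)_\bbQ=\bbQ$ for every regular surface over $\overline{\bbQ}$. Applying Theorem~\ref{thm:cycles} to all pairs of points, we obtain:

\begin{corollary}
If $KS_{NC}$ holds for all smooth proper dg categories over $\overline{\bbQ}$, then $CH_0(S)_\bbQ=\bbQ$ for every regular surface $S$ over $\overline{\bbQ}$, and in particular for every $K3$ surface over $\overline{\bbQ}$.
\end{corollary}

\subsection*{Notations}
From now on $k$ is a field of characteristic zero. We use cohomological gradings. All functors, tensor products, limits and colimits are derived.

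\section{Background on dg categories}

We work in the $\infty$-category of small dg categories up to Morita equivalence; see \cite{Keller}. Thus every dg category $\cA$, including every tensor product and every quotient, is tacitly replaced by its pretriangulated idempotent completion. An object {\em generates} $\cA$ if it is contained in no smaller thick subcategory. We write $\cA(a,b)$ for the complex of morphisms and $\cD(\cA)$ for the derived category of modules, whose compact objects form $\cA$. The category $\cA$ is {\em proper} if each $\cA(a,b)$ has finite dimensional total cohomology, and {\em smooth} if the diagonal bimodule $\Delta_\cA$ is compact. A quotient of a smooth category is smooth, since the quotient functor takes the diagonal to the diagonal.

A functor $\rho\colon\cA\to\cB$ extends to a colimit preserving functor $\cD(\cA)\to\cD(\cB)$, still denoted by $\rho$. Its right adjoint $\rho^R$ also preserves colimits. A functor between smooth proper categories has both adjoints already on the small categories.

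We use two facts about the quotient of $\cA$ by a thick subcategory $\cN$. First, by \cite{Drinfeld},
\begin{equation}\label{eq:drinfeld}
\fib\big(\cA(a,b)\to(\cA/\cN)(a,b)\big)\simeq\cA(-,b)\otimes_\cN\cA(a,-)\,.
\end{equation}
Second, for every object $x$ of $\cA/\cN$, the object $x\oplus x[1]$ lifts to $\cA$; see \cite{Neeman}.

\section{Background on noncommutative motives}\label{sec:motives}

A {\em localizing invariant} is a functor from dg categories to a stable $\infty$-category which takes each sequence $\cN\to\cA\to\cA/\cN$ to a fiber sequence. It is {\em $\bbA^1$-invariant} if it inverts the functors $\cA\to\cA\otimes k[t]$. In that case it also inverts $\cA\to\cA\otimes R$ when $R$ is a graded polynomial or exterior algebra on one generator $z$, because of the homotopy $z\mapsto tz$.

Tabuada \cite{A1} constructed the universal $\bbA^1$-invariant localizing invariant preserving filtered colimits. We tensor the morphism groups of its homotopy category with $\bbQ$, and obtain a triangulated category $\Mot$. We write $M(\cA)$ for the object defined by $\cA$, and put $M(X):=M(\perf(X))$ and $\one:=M(k)$. For $\cA$ smooth and proper, by \cite{A1},
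$$\Hom(M(\cA),M(\cB)[i])=KH_{-i}(\cA^\op\otimes\cB)_\bbQ\,,$$
where $KH$ is homotopy $K$-theory. In particular, for smooth projective $X$ and $X'$,
\begin{equation}\label{eq:vanishing}
\Hom(M(X),M(X')[i])=0\quad\text{for }i>0\,,
\end{equation}
and the morphisms $M(X)\to M(X')$ are the same as in $\NChow(k)_\bbQ$. We denote a functor and the morphism it induces in $\Mot$ by the same letter.

For $k=\bbC$, Blanc \cite{Blanc} defined the topological $K$-theory $\Ktop$ of dg categories. It is a localizing invariant which preserves filtered colimits, and it is $\bbA^1$-invariant since it can be computed from $KH$; see \cite{AH}. It therefore induces a homological functor $H$ from $\Mot$ to $\bbZ/2$-graded vector spaces, with $H(M(\cA))=\Ktop_\ast(\cA)_\bbQ$. For smooth projective $X$, this is the rational topological $K$-theory of $X(\bbC)$, and the natural Chern character
\begin{equation}\label{eq:chern}
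\Ktop(\cA)\otimes\bbC\longrightarrow HP(\cA)
\end{equation}
of \cite{Blanc} is an equivalence for $\cA=\perf(X)$. The target $HP$ is an $\bbA^1$-invariant localizing invariant as well.

Finally, we use Kimura's nilpotence theorem: in a rigid $\bbQ$-linear tensor category with $\End(\one)=\bbQ$, a numerically trivial endomorphism of a finite dimensional object is nilpotent; see \cite{Kimura} and \cite[\S9]{AK}.

\section{Proof of Theorem~\ref{thm:gluing}}

Let $G_\pm$ be a generator of $\cW_\pm$. By condition (ii), for $e\gg0$ there are endomorphisms $\varphi_\pm$ of $G_\pm$, of degree $\pm2e$, with $\rho_\pm(\varphi_\pm)=u^{\pm e}$. By the same condition,
\begin{equation}\label{eq:telescope}
H^\ast\cW_\pm(G_\pm,G_\pm)[\varphi_\pm^{-1}]\stackrel{\sim}{\longrightarrow}H^\ast\cF(\rho_\pm G_\pm,\rho_\pm G_\pm)\,,
\end{equation}
where the left-hand side is the colimit along composition with $\varphi_\pm$.

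\begin{lemma}\label{lem:localization}
The functor $\rho_\pm$ identifies $\cF$ with the quotient of $\cW_\pm$ by the thick subcategory $\cK_\pm$ generated by $\cone(\varphi_\pm)$.
\end{lemma}

\begin{proof}
We drop the signs. Let $G[\varphi^{-1}]\in\cD(\cW)$ be the telescope of $\varphi$. Its image under $\rho$ is $\rho G$, and the adjoint map $G[\varphi^{-1}]\to\rho^R\rho G$ is invertible by \eqref{eq:telescope}. Hence the counit $\rho\rho^R\to\id$ is invertible on the generator $\rho G$, so $\rho^R$ is fully faithful. The kernel of $\rho$ in $\cD(\cW)$ is then generated, as a localizing subcategory, by the cone of $G\to G[\varphi^{-1}]$. This is the colimit of the objects $\cone(\varphi^j)$, which lie in $\cK$. Conversely, $\rho$ kills $\cK$.
\end{proof}

Put $\cT:=\cW_+\times_\cF\cW_-$, with projections $p_\pm$. The proof has three steps.

\subsection*{Step 1: generators}
We follow the argument used for schemes in \cite{BV}. Consider the fiber product $\cD:=\cD(\cW_+)\times_{\cD(\cF)}\cD(\cW_-)$. The objects of $\cT$ are compact in $\cD$. The projection $p_-\colon\cD\to\cD(\cW_-)$ has kernel $\cD(\cK_+)$ and the fully faithful right adjoint
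\begin{equation}\label{eq:adjoint}
b\longmapsto(\rho_+^R\rho_-b,\,b)\,.
\end{equation}
The object $\rho_-(G_-\oplus G_-[1])$ lifts to $\cW_+$, so $G_-\oplus G_-[1]$ lifts to an object $G$ of $\cT$. An object of $\cD$ which is right orthogonal to $\cK_+$ lies in the image of \eqref{eq:adjoint}. If it is also right orthogonal to $G$, it vanishes. Therefore $\cD=\cD(\cT)$, the object $G\oplus\cone(\varphi_+)$ generates $\cT$, and $\cT/\cK_+=\cW_-$. Since also $\cW_+/\cK_+=\cF$, localizing invariants preserve the fiber product. The same statements hold with the signs exchanged, and for the opposite categories.

\subsection*{Step 2: properness}
The complex $\cT(a,b)$ is the fiber of the map
$$\cW_+(a_+,b_+)\oplus\cW_-(a_-,b_-)\longrightarrow\cF(\rho_+a_+,\rho_+b_+)\,.$$
Both sides have finite dimensional cohomology in each degree. By Definition~\ref{def:filling}, the map is bijective on $H^i$ for $|i|\gg0$. Thus $\cT$ is proper.

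\subsection*{Step 3: smoothness}
The tensor product with a compactly generated category preserves limits. By Step 1, $\cD(\cT^\op\otimes\cT)$ is therefore the limit of the finite diagram formed by the categories $\cD(\cA^\op\otimes\cB)$ with $\cA,\cB\in\{\cW_+,\cF,\cW_-\}$. The transition functors preserve compact objects. So it suffices to show that $\Delta_\cT$ has compact image in the four categories $\cD(\cW_\alpha^\op\otimes\cW_\beta)$. This image is the kernel of the functor $p_\beta p_\alpha^R$. For $\alpha=\beta$ it is the diagonal of $\cW_\alpha$, which is compact. The two remaining cases are symmetric, so let $\cW:=\cW_+^\op\otimes\cW_-$ and
$$\rho:=\rho_+^\op\otimes\rho_-\colon\cW\longrightarrow\cF^\op\otimes\cF=\cX^\op\otimes\cX\otimes k[u_1^{\pm1},u_2^{\pm1}]\,.$$
By \eqref{eq:adjoint} and its counterpart for $p_+$, the image in question is $\rho^R\Delta_\cF$.

The generator $Q:=G_+\boxtimes G_-$ of $\cW$ has the endomorphism $\psi:=\varphi_+\boxtimes\varphi_-$ of degree zero. By \eqref{eq:telescope}, the unit $Q\to\rho^R\rho Q$ induces on $\Hom^\ast(Q,-)$ the localization at $\psi$. Hence $\psi$ acts locally nilpotently on $\Hom^\ast(Q,-)$ of the cone of the unit, and $\psi-1$ acts invertibly on this cone. It follows that the compact object $Q':=\cone(\psi-1)$ satisfies $Q'\simeq\rho^R\rho Q'$.

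Put $R:=k[u_1^{\pm1},u_2^{\pm1}]$ and $R':=R/(u_1^eu_2^{-e}-1)$. Then $\rho Q'=\rho Q\otimes_RR'$. As $\cX$ is smooth and $\rho Q$ is a generator, $\Delta_\cX\boxtimes R$ lies in the thick subcategory generated by $\rho Q$. So $\Delta_\cX\boxtimes R'$ lies in the thick subcategory generated by $\rho Q'$, and so does its direct summand $\Delta_\cF=\Delta_\cX\boxtimes R/(u_1-u_2)$. Applying $\rho^R$, we see that $\rho^R\Delta_\cF$ lies in the thick subcategory generated by $Q'$. It is thus compact, and Theorem~\ref{thm:gluing} is proved.

\section{Spherical functors and fillings}

Let $r\colon\cZ\to\cX$ be a functor between smooth proper dg categories, $s$ its left adjoint, and $\Phi:=\cone(\id\to rs)$. We use the following form of the notion of spherical functor of Anno--Logvinenko \cite{AL}.

\begin{definition}\label{def:spherical}
The functor $r$ is {\em spherical} if $\Phi$ is an equivalence and $\Hom(a,sx)=0$ for all $x\in\cX$ and all $a\in\cD(\cZ)$ with $ra=0$.
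\end{definition}

\begin{lemma}\label{lem:theta}
If $r$ is spherical, the composite
$$\theta\colon\cZ(a,sx)\longrightarrow\cX(ra,rsx)\longrightarrow\cX(ra,\Phi x)$$
is a quasi-isomorphism for all $a\in\cD(\cZ)$ and $x\in\cX$.
\end{lemma}

\begin{proof}
Both sides turn colimits in $a$ into limits, and vanish when $ra=0$. Every $a$ is an extension of an object killed by $r$ by an object of the localizing subcategory generated by $s\cX$. We may thus assume that $a=sy$. Then $\theta$ is a map $\cX(y,rsx)\to\cX(rsy,\Phi x)$ compatible with the projections to $\cX(y,\Phi x)$. On the fibers of these projections it is $\Phi\colon\cX(y,x)\to\cX(\Phi y,\Phi x)$, which is a quasi-isomorphism.
\end{proof}

The next lemma is a version of the known composition of spherical functors \cite{Barbacovi,HLS}. Given spherical functors $r_i\colon\cZ_i\to\cX$ for $i=1,2$, let $\cZ_1\ast\cZ_2$ be the category of triples $a=(a_1,a_2,\mu)$, with $a_i\in\cZ_i$ and $\mu\colon r_1a_1\to r_2a_2$. The complex of morphisms from $a$ to $b$ is
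\begin{equation}\label{eq:homs}
\cZ_1(a_1,b_1)\times_{\cX(r_1a_1,\,r_2b_2)}\cZ_2(a_2,b_2)\,.
\end{equation}
This category is glued from $\cZ_1$ and $\cZ_2$ along a perfect bimodule, so it is smooth and proper; see \cite{Orlov}. Its modules are the analogous triples with $a_i\in\cD(\cZ_i)$.

\begin{lemma}\label{lem:composition}
The functor $r\colon\cZ_1\ast\cZ_2\to\cX$, $a\mapsto\fib(\mu)$, is spherical. One has
$$sx=(s_1x,\ s_2\Phi_1x,\ r_1s_1x\to\Phi_1x\to r_2s_2\Phi_1x)\qquad\text{and}\qquad\Phi\simeq\Phi_2\Phi_1[-1]\,.$$
\end{lemma}

\begin{proof}
Define $sx$ by this formula and take $a=sx$ in \eqref{eq:homs}. The second factor is $\cX(\Phi_1x,r_2b_2)$, which is the fiber of $\cX(r_1s_1x,r_2b_2)\to\cX(x,r_2b_2)$. So \eqref{eq:homs} is the fiber of $\cX(x,r_1b_1)\to\cX(x,r_2b_2)$, and $s$ is left adjoint to $r$. The cone of $x\to rsx$ is the fiber of $\Phi_1x\to r_2s_2\Phi_1x$, namely $\Phi_2\Phi_1x[-1]$.

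Now let $ra=0$, so that $y:=r_1a_1\simeq r_2a_2$, and take $b=sx$ in \eqref{eq:homs}. By Lemma~\ref{lem:theta}, the first factor is $\cX(y,\Phi_1x)$, which is the fiber of $\cX(y,r_2s_2\Phi_1x)\to\cX(y,\Phi_2\Phi_1x)$. So \eqref{eq:homs} is the fiber of the map $\theta$ for $r_2$, and it vanishes.
\end{proof}

\subsection*{The category of a word}
Let $X_0$ be a smooth projective geometrically connected variety. Put $\cX_0:=\perf(X_0)$ and $\cX:=\cX_0\times\cX_0$. An autoequivalence $g$ of $\cX_0$ defines a functor $r_g\colon\cX_0\to\cX$, with left adjoint $s_g$ and with $h_g:=\cone(\id\to r_gs_g)$ given by
$$r_g(a)=(a,ga)\,,\qquad s_g(x,y)=x\oplus g^{-1}y\,,\qquad h_g(x,y)=(g^{-1}y,gx)\,.$$
Since $r_g$ is conservative, it is spherical. Note that $h_g^2\simeq\id$ and $s_gh_g\simeq s_g$.

Given autoequivalences $g_1,\ldots,g_m$, we apply Lemma~\ref{lem:composition} repeatedly, adding one factor on the right at each step. We obtain a spherical functor
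$$r\colon\cZ(g_1,\ldots,g_m)\longrightarrow\cX\qquad\text{with}\qquad\Phi\simeq h_{g_m}\cdots h_{g_1}[1-m]\,.$$
The projections onto the $m$ factors, with the sign of all but the first one changed, identify the motive of $\cZ(g_1,\ldots,g_m)$ with $M(X_0)^{\oplus m}$. In these coordinates, the $j$th components of $r$ and of $s$ are
\begin{equation}\label{eq:components}
r_{g_j}\qquad\text{and}\qquad s_{g_j}\circ(-h_{g_{j-1}})\circ\cdots\circ(-h_{g_1})\,.
\end{equation}

\begin{proposition}\label{prop:filling}
Let $\cZ=\cZ(g_1,\ldots,g_m)$, let $\cN$ be the thick subcategory generated by $s\cX$, and let $\cW:=\cZ/\cN$. Assume one of the following:
\begin{itemize}
\item[$(+)$] $m=4$ and $g_1=\cdots=g_4=\id$;
\item[$(-)$] $h_{g_m}\cdots h_{g_1}\simeq[m]$.
\end{itemize}
Then $\cW$ is a filling of $\cF=\cX[u^{\pm1}]$ of the corresponding sign. Moreover, before passing to the homotopy category, there is a cartesian square of motives
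$$\xymatrix{M(\cZ)\ar[r]\ar[d]_-r&M(\cW)\ar[d]^-\rho\\ M(\cX)\ar[r]&M(\cF)\,.}$$
Its bottom map is induced by $k\to k[u^{\pm1}]$, and the fiber of its top map is $s\colon M(\cX)\to M(\cZ)$.
\end{proposition}

\begin{proof}
In case $(+)$, everything is obtained from the case of a point by tensoring with $\cX_0$. So in that case we assume $\cX_0=\perf(k)$. Put $n=3$ in case $(+)$ and $n=-1$ in case $(-)$. Then $\Phi\simeq[-n]$. The Hochschild cohomology $HH^\ast(\cX)$ vanishes in negative degrees, equals $k\times k$ in degree zero, and in case $(+)$ vanishes in positive degrees.

Let $\Lambda:=k[\epsilon]/\epsilon^2$, with $\epsilon$ of degree $n$. Its standard free resolution has generators $e_j$, $j\geq1$, of degree $j(n-1)+1$, where $e_1$ maps to $\epsilon$ and $de_j=\sum_i\pm e_ie_{j-i}$.

\smallskip\noindent{\em The monad.}
We claim that the monad $rs$ is isomorphic to $-\otimes\Lambda$. The connecting map of the triangle $\id\to rs\to[-n]$ lies in $HH^{n+1}(\cX)$. It vanishes in case $(+)$ for degree reasons. In case $(-)$ it is a pair of scalars. If one of them were nonzero, then $rs$, and hence $s$, would vanish on a factor of $\cX$. This is false, as the first component of $s$ is $s_{g_1}$. So the triangle splits.

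The dg algebra $B$ of natural transformations $\id\to rs$ therefore has cohomology $HH^\ast(\cX)\oplus HH^{\ast-n}(\cX)$. Send $e_1$ to a cocycle representing the unit of the second summand. The obstructions to defining the images of the other $e_j$ lie in $H^{j(n-1)+2}(B)$, $j\geq2$, and these groups vanish in both cases. We obtain a morphism of dg algebras $\Lambda\to B$. It is adjoint to a morphism of monads $-\otimes\Lambda\to rs$, which is invertible by construction.

\smallskip\noindent{\em The functor $\rho$.}
It follows that $r$ lifts to $\widetilde r\colon\cD(\cZ)\to\cD(\cX\otimes\Lambda)$, and that the left adjoint $\widetilde s$ of $\widetilde r$ identifies $\cN':=\perf(\cX\otimes\Lambda)$ with $\cN$. Let $\cH\subset\cD(\cX\otimes\Lambda)$ be the full subcategory of modules which are perfect over $\cX$. Then $\widetilde r$ restricts to a functor $\lambda\colon\cZ\to\cH$, which maps $\cN$ equivalently onto $\cN'$.

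Every $\Lambda$-module with finite dimensional cohomology is an iterated extension of shifts of $k$. Indeed, the operations of its minimal model have degrees $j(n-1)+1$, $j\geq 1$, which are all positive or all negative. The endomorphism algebra of $k$ is $k[z]$, with $z$ of degree $1-n$, and $\Lambda$ is a shift of $\cone(z)$. Since $\cX$ is smooth and proper, we obtain
$$\cH\simeq\cX\otimes k[z]\qquad\text{and}\qquad\cH/\cN'\simeq\cX\otimes k[z^{\pm1}]=\cF\,,$$
where $z=u^{-1}$ in case $(+)$ and $z=u$ in case $(-)$. Let $\rho\colon\cW\to\cF$ be the functor induced by $\lambda$.

The restriction of $\lambda$ to the first factor $\cX_0\subset\cZ$ is given by an action of $\Lambda$ on the functor $r_{g_1}$. The endomorphism algebra of this functor has cohomology $HH^\ast(\cX)$, which vanishes in the degrees of all the $e_j$. So the action is homotopic to the trivial one. Since the image of $r_{g_1}$ generates $\cX$, the image of $\lambda$ generates $\cH$, and the image of $\rho$ generates $\cF$.

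\smallskip\noindent{\em Morphisms.}
The map $\cZ(a,b)\to\cH(\lambda a,\lambda b)$ is induced by the counit $\widetilde s\,\widetilde ra\to a$, whose cone is killed by $r$. It is thus a quasi-isomorphism if $a\in\cN$, and also, by Definition~\ref{def:spherical}, if $b\in\cN$. By \eqref{eq:drinfeld}, the square
$$\xymatrix{\cZ(a,b)\ar[r]\ar[d]&\cW(a,b)\ar[d]\\ \cH(\lambda a,\lambda b)\ar[r]&\cF(\rho a,\rho b)}$$
is then cartesian for all $a,b\in\cZ$. The upper left corner has finite dimensional total cohomology. The lower left corner is a perfect $k[z]$-module, and the bottom map is its localization at $z$. In case $(+)$, the degree of $z$ is negative. So the left column is acyclic in large positive degrees, and the bottom map is a quasi-isomorphism in large negative degrees. This gives conditions (i) and (ii) of Definition~\ref{def:filling}. In case $(-)$ the directions are reversed. Being a quotient of $\cZ$, the category $\cW$ is smooth and has a generator.

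\smallskip\noindent{\em Motives.}
The square formed by $M(\cZ)$, $M(\cW)$, $M(\cH)$ and $M(\cF)$ is cartesian, with horizontal fibers $M(\cN)\simeq M(\cN')$. By $\bbA^1$-invariance, $s$ induces $M(\cX)\simeq M(\cN)$, and $k\to k[z]$ induces $M(\cX)\simeq M(\cH)$. The inverse of the latter equivalence is induced by forgetting the action of $\Lambda$, which takes $\lambda$ to $r$.
\end{proof}

\section{Proof of Theorem~\ref{thm:cycles}}

\subsection*{A relation between autoequivalences}
Fix an elliptic curve $E$ over $\bbQ$ without complex multiplication, and let $A:=(E\times E)_k$. Let $\mathsf{S}$ be the Fourier--Mukai transform along the first factor. Let $\Gamma$ be the group of isomorphism classes of autoequivalences of $\perf(A)$ generated by $\mathsf{S}$, by the pull-backs along $GL_2(\bbZ)$, and by the tensor products with symmetric line bundles.

\begin{lemma}\label{lem:commutators}
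The shift $[2]$ is a product of commutators in $\Gamma$.
\end{lemma}

\begin{proof}
For a linear form $f\colon A\to E$ with integer coefficients, put $L_f:=f^\ast\cO_E(0)$. The functors $-\otimes L_f$ with $f$ primitive are conjugate under $GL_2(\bbZ)$, so they have the same class $\tau$ in the abelianization of $\Gamma$. If $x,y$ are the two projections, the theorem of the cube gives $L_{x+y}\otimes L_{x-y}\simeq L_x^{2}\otimes L_y^{2}$. Hence $2\tau=0$. With $\mathsf{T}:=-\otimes L_x$, Mukai's relations \cite[Thm.~3.13]{Mukai} give $\mathsf{S}^4\simeq[-2]\simeq(\mathsf{TS})^6$. So $[2]\simeq(\mathsf{TS})^{12}\mathsf{S}^{-12}$ has class $12\tau=0$.
\end{proof}

\begin{lemma}\label{lem:class}
There is a class $c\in K_0(A\times A)_\bbQ$ with $\chi(c,c)\neq0$ which is fixed by $g\boxtimes g$ for all $g\in\Gamma$.
\end{lemma}

\begin{proof}
We identify $K_0(-)_\bbQ$ with $CH^\ast(-)_\bbQ$ by the Chern character. By O'Sullivan \cite{OSullivan}, the rational Chow ring of an abelian variety contains a subring of {\em symmetrically distinguished} cycles. It contains the symmetric divisor classes, is stable under pull-back and push-forward along homomorphisms, and injects into cycles modulo numerical equivalence. In particular, it is stable under the functors $g\boxtimes g$.

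Let $V\subset H^2((E\times E)(\bbC),\bbQ)$ be the smallest rational subspace whose complexification contains $H^{2,0}$. It is the orthogonal complement of the N\'eron--Severi group, and has dimension $3$. Autoequivalences preserve rational cohomology, the line $H^{2,0}$, and the Mukai pairing. So they act on $V$ by isometries, and fix the element $\overline c\in V\otimes V$ which is dual to the intersection form. Its self-intersection is $3$.

The class $\overline c$ is the K\"unneth component of the diagonal of $A$ in $H^2\otimes H^2$, minus its N\'eron--Severi part. It is therefore a polynomial in symmetric divisor classes. The same polynomial defines a symmetrically distinguished cycle $c$. The cycle $(g\boxtimes g)c-c$ is symmetrically distinguished and homologically trivial, hence zero.
\end{proof}

\subsection*{The category $\cT(S,p,q)$}
Write $[2]$ as a product of $\ell$ commutators in $\Gamma$, and put $N:=3\ell+2$. Let $b\colon Y\to S$ be the blow-up of $p$ and $q$, with exceptional curves $E_p$ and $E_q$. We take
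$$X_0:=A^{2N}\times Y\,,\qquad\cX_0=\perf(X_0)\,,\qquad\cX=\cX_0\times\cX_0\,.$$
The group $\Gamma$ acts on $\cX_0$ by $g\mapsto g^{\boxtimes2N}\boxtimes\id$, and $[2]\in\Gamma$ acts as $[4N]$. We denote by $\sigma$ the action of $-1\in GL_2(\bbZ)$, and put $t_p:=-\otimes\cO_Y(-E_p)$ and $t_q:=-\otimes\cO_Y(-E_q)$.

The autoequivalence $\delta(g):=h_{\id}h_g$ of $\cX$ is $(g,g^{-1})$. For $f,g\in\Gamma$ we have
\begin{align*}
\delta(f)\,\delta(g)\,\delta((gf)^{-1})&=(fgf^{-1}g^{-1},\ \id)\,,\\
\delta(f^{-1})\,\delta(g^{-1})\,\delta(gf)&=(\id,\ fgf^{-1}g^{-1})\,.
\end{align*}
So the shift $[4N]$ of $\cX$ is a product of $12\ell$ functors $h_g$ with $g\in\Gamma$. Put $m:=12\ell+8=4N$, write this product as $h_{g_m}\cdots h_{g_9}$, and set
$$(g_1,\ldots,g_8):=(\id,\id,\sigma,\sigma,t_q,t_q,t_p,t_p)\,.$$
Since $h_g^2\simeq\id$, we have $h_{g_m}\cdots h_{g_1}\simeq[m]$. Proposition~\ref{prop:filling} now applies to
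$$\cZ_-:=\cZ(g_1,\ldots,g_m)\qquad\text{and}\qquad\cZ_+:=\cZ(\id,\id,\id,\id)\,,$$
whose functors we denote by $r_\pm$ and $s_\pm$. It gives fillings $\cW_\pm$ of $\cF=\cX[u^{\pm1}]$. We define
$$\cT=\cT(S,p,q):=\cW_+\times_\cF\cW_-\,.$$
This category is smooth and proper by Theorem~\ref{thm:gluing}.

We make all the choices over a finitely generated field of definition of $(S,p,q)$. The construction commutes with extension of scalars. The two hypotheses of Theorem~\ref{thm:cycles} descend to a finitely generated subfield of $k$ and persist under field extensions, and rational Chow groups inject under field extensions. We may therefore assume from now on that $k=\bbC$.

\subsection*{The motive of $\cT$}
Put $P:=M(\cT)$ and
$$D:=M(\cX)=M(X_0)^{\oplus2}\,,\qquad C:=M(\cZ_-)\oplus M(\cZ_+)=M(X_0)^{\oplus m}\oplus M(X_0)^{\oplus4}\,,$$
and let $d:=(r_-,-r_+)\colon C\to D$.

\begin{lemma}\label{lem:triangles}
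There are distinguished triangles
$$P'\stackrel{j}{\longrightarrow}C\stackrel{d}{\longrightarrow}D\stackrel{\partial}{\longrightarrow}P'[1]\,,\qquad D\stackrel{v}{\longrightarrow}P'\stackrel{w}{\longrightarrow}P\longrightarrow D[1]\,,$$
such that the component of $jv$ in $M(\cZ_-)$ is $s_-$. The map $H(jv)$ is injective on the odd part of $H(D)$. The Chern character \eqref{eq:chern} is an equivalence for $\cT$.
\end{lemma}

\begin{proof}
Let $P':=M(\cZ_+)\times_DM(\cZ_-)$. This gives the first triangle. By Theorem~\ref{thm:gluing}, $P=M(\cW_+)\times_{M(\cF)}M(\cW_-)$. The two squares of Proposition~\ref{prop:filling} give a map $w\colon P'\to P$. As they are cartesian, the fiber of $w$ maps isomorphically onto the fiber of $M(\cZ_-)\to M(\cW_-)$. This gives the second triangle.

Let $\alpha\in H(D)$ be killed by $s_-$. The equality $s_g\alpha=0$ implies $-h_g\alpha=\alpha$, because $r_gs_g=1+h_g$. So \eqref{eq:components} shows inductively that $s_{g_i}\alpha=0$ for all $i$. Write $\alpha=(\alpha_1,\alpha_2)$. Taking $i=1$ and $i=3$, we get $\alpha_1=-\alpha_2$ and $\sigma\alpha_2=\alpha_2$. Since $Y$ has no odd rational cohomology, $\sigma$ acts as $-1$ on the odd part of $H(M(X_0))$. Hence $\alpha=0$ if $\alpha$ is odd.

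The Chern character is an equivalence for $\cX_0$, and hence for $\cZ_\pm$. By $\bbA^1$-invariance it is an equivalence for $\cX\otimes\Lambda$ and $\cX\otimes k[z]$. By localization it is then an equivalence for $\cF$, for $\cW_\pm$, and for $\cT$.
\end{proof}

Consider the morphism $\xi:=[\cO_p]-[\cO_q]\colon\one\to M(S)$. It vanishes if and only if $[p]=[q]$ in $CH_0(S)_\bbQ$, and $H(\xi)=0$. The next lemma locates $\xi$ inside $d$.

\begin{lemma}\label{lem:xi}
There is a commutative diagram
$$\xymatrix{\one\ar[r]^-{i_1}\ar[d]_-\xi&C\ar[r]^-{\pi_1}\ar[d]_-d&\one\ar[d]^-\xi\\ M(S)\ar[r]_-{i_0}&D\ar[r]_-{\pi_0}&M(S)}$$
with $\pi_1i_1=1$ and $\pi_1jv=0$.
\end{lemma}

\begin{proof}
Let $c_N:=c^{\boxtimes N}\colon\one\to M(A^{2N})$ and $\kappa:=\chi(c_N,-)/\chi(c_N,c_N)\colon M(A^{2N})\to\one$. Both are $\Gamma$-invariant by Lemma~\ref{lem:class}, and $\kappa c_N=1$. Let $\chi_S\colon M(S)\to\one$ be given by global sections. Put $\Pi:=1-[\cO_q]\circ\chi_S$, so that $\Pi[\cO_q]=0$ and $\Pi[\cO_p]=\xi$. Define
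$$\pi:=\kappa\boxtimes(\Pi\circ b_\ast)\colon M(X_0)\to M(S)\,,\qquad\pi_0:=(\pi,-\pi)\,.$$
Then $\pi_0r_g=\pi\circ(1-g)$, which vanishes for $g\in\Gamma$.

Let $\chi_p\colon M(Y)\to\one$ be restriction to $E_p$ followed by global sections, and define $\chi_q$ likewise. The sequence $\cO(-E_p)\to\cO\to\cO_{E_p}$ gives $b_\ast(1-t_p)=[\cO_p]\circ\chi_p$ on $M(Y)$, and similarly for $q$. Thus
$$\pi_0r_{t_q}=0\qquad\text{and}\qquad\pi_0r_{t_p}=\xi\circ\eta\,,\quad\text{where }\eta:=\kappa\boxtimes\chi_p\,.$$
Let $\pi_1$ be $\eta$ on the summands number $7$ and $8$ of $M(\cZ_-)$, and zero on the other summands of $C$. Then $\pi_0d=\xi\pi_1$. Since $g_7=g_8$ and $s_gh_g=s_g$, the components number $7$ and $8$ of $s_-$ are opposite by \eqref{eq:components}. Hence $\pi_1jv=0$.

Now put $y_p:=c_N\boxtimes[\cO_{E_p}]$ and $y_q:=c_N\boxtimes[\cO_{E_q}]$. Since $E_p^2=-1$, we have $\eta y_p=-1$ and $(1-t_p)y_p=-c_N\boxtimes b^\ast[\cO_p]$. The latter formula also holds for $q$. Let $i_1$ have the components $y_p-y_q$, $y_q$ and $-y_p$ in the summands number $1$, $5$ and $7$ of $M(\cZ_-)$, and no others. Then $\pi_1i_1=1$ and
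$$di_1=\big(0,\ (1-t_p)y_p-(1-t_q)y_q\big)=(0,\,-c_N\boxtimes b^\ast\xi)\,.$$
So we can take $i_0:=(0,\,-c_N\boxtimes b^\ast)$.
\end{proof}

\subsection*{Conclusion of the proof}
Assume $C_{NC}(\cT)$. By the last assertion of Lemma~\ref{lem:triangles}, there is an endomorphism $\varepsilon$ of $P$ which acts as $+1$ on the even part of $H(P)$ and as $-1$ on the odd part. The idea is that $\varepsilon$ must commute with $\xi$, while acting with opposite signs on its source and its target.

By \eqref{eq:vanishing} and the first triangle, $\Hom(P',D[1])=0$. So there is $\varepsilon'\in\End(P')$ with $w\varepsilon'=\varepsilon w$. Since $\Hom(D[-1],C)=0$, the morphism $\varepsilon'$ extends to an endomorphism $(\varepsilon',\varepsilon_1,\varepsilon_0)$ of the first triangle:
$$j\varepsilon'=\varepsilon_1j\,,\qquad d\varepsilon_1=\varepsilon_0d\,,\qquad\partial\varepsilon_0=\varepsilon'[1]\,\partial\,.$$

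\smallskip\noindent{\em Claim 1: $\pi_1\varepsilon_1i_1=1$.}
This is an equality in $\End(\one)=\bbQ$, so it can be checked after applying $H$. Let $\alpha\in H(C)$ be the even class defined by $i_1$. We have $d\alpha=0$, because $di_1=i_0\xi$. Thus $\alpha=j\beta$ for an even class $\beta\in H(P')$. The class $\varepsilon'\beta-\beta$ is killed by $w$, so it lies in the image of $v$, and it is killed by $\pi_1j$. Hence $\pi_1\varepsilon_1\alpha=\pi_1\alpha=1$.

\smallskip\noindent{\em Claim 2: the endomorphism $\nu:=\pi_0(\varepsilon_0+1)i_0$ of $M(S)$ satisfies $H(\nu)=0$.}
Let $\alpha\in H(D)$ be even. Then $\partial\alpha$ is an odd class of $H(P')$, so the class $(\varepsilon'+1)\partial\alpha=\partial(\varepsilon_0+1)\alpha$ is killed by $w$. It therefore equals $v\beta$ for an odd class $\beta\in H(D)$. Since $j\partial=0$, we have $jv\beta=0$, and $\beta=0$ by Lemma~\ref{lem:triangles}. Consequently $(\varepsilon_0+1)\alpha$ lies in the image of $H(d)$. This image is killed by $\pi_0$, because $\pi_0d=\xi\pi_1$. As $H(M(S))$ is purely even, the claim follows.

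\smallskip
By Lemma~\ref{lem:xi} and Claim 1,
$$\nu\xi=\pi_0(\varepsilon_0+1)d\,i_1=\pi_0d\,(\varepsilon_1+1)i_1=\xi\,\pi_1(\varepsilon_1+1)i_1=2\xi\,.$$
By Claim 2, the correspondence $\nu$ is homologically trivial, and hence numerically trivial. If $KS_{NC}(\perf(S))$ holds, then $\nu$ is nilpotent by Kimura's theorem, and $\nu\xi=2\xi$ forces $\xi=0$. This proves Theorem~\ref{thm:cycles}.

\begin{remark}
The category $\cT$ is not geometric in the sense of Orlov \cite{Orlov}, which explains why it has no bearing on the commutative conjectures. Indeed, by Lemma~\ref{lem:triangles} and \eqref{eq:vanishing}, the group $KH_{-1}(\cT)_\bbQ=\Hom(\one,P[1])$ is the cokernel of $\Hom(\one,d)$. It is nonzero, because the functional $(\kappa\boxtimes\mathrm{rank},\,-\kappa\boxtimes\mathrm{rank})$ vanishes on the image of $d$. An admissible subcategory of $\perf(X)$, with $X$ smooth and projective, has $KH_{-1}=0$.
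\end{remark}

\begin{thebibliography}{99}

\bibitem{AK} Y.~Andr\'e and B.~Kahn, {\em Nilpotence, radicaux et structures mono\"\i dales}. With an appendix by P.~O'Sullivan. Rend. Sem. Mat. Univ. Padova {\bf 108} (2002).

\bibitem{AL} R.~Anno and T.~Logvinenko, {\em Spherical DG-functors}. J. Eur. Math. Soc. {\bf 19} (2017).

\bibitem{AH} B.~Antieau and J.~Heller, {\em Some remarks on topological $K$-theory of dg categories}. Proc. Amer. Math. Soc. {\bf 146} (2018).

\bibitem{Barbacovi} F.~Barbacovi, {\em On the composition of two spherical twists}. Preprint (2020).

\bibitem{Blanc} A.~Blanc, {\em Topological $K$-theory of complex noncommutative spaces}. Compos. Math. {\bf 152} (2016).

\bibitem{BV} A.~Bondal and M.~Van den Bergh, {\em Generators and representability of functors in commutative and noncommutative geometry}. Mosc. Math. J. {\bf 3} (2003).

\bibitem{Drinfeld} V.~Drinfeld, {\em DG quotients of DG categories}. J. Algebra {\bf 272} (2004).

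\bibitem{Dyckerhoff} T.~Dyckerhoff, {\em $\bbA^1$-homotopy invariants of topological Fukaya categories of surfaces}. Compos. Math. {\bf 153} (2017).

\bibitem{GGP} M.~Green, P.~Griffiths and K.~Paranjape, {\em Cycles over fields of transcendence degree $1$}. Michigan Math. J. {\bf 52} (2004).

\bibitem{HLS} D.~Halpern-Leistner and I.~Shipman, {\em Autoequivalences of derived categories via geometric invariant theory}. Adv. Math. {\bf 303} (2016).

\bibitem{KS} M.~Kapranov and V.~Schechtman, {\em Perverse schobers}. arXiv:1411.2772.

\bibitem{Keller} B.~Keller, {\em On differential graded categories}. International Congress of Mathematicians (Madrid), Vol.~II, Eur. Math. Soc. (2006).

\bibitem{Kimura} S.-I.~Kimura, {\em Chow groups are finite dimensional, in some sense}. Math. Ann. {\bf 331} (2005).

\bibitem{MT} M.~Marcolli and G.~Tabuada, {\em Noncommutative numerical motives, Tannakian structures, and motivic Galois groups}. J. Eur. Math. Soc. {\bf 18} (2016).

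\bibitem{MTsurvey} M.~Marcolli and G.~Tabuada, {\em Noncommutative motives and their applications}. arXiv:1311.2867.

\bibitem{Mazza} C.~Mazza, {\em Schur functors and motives}. $K$-Theory {\bf 33} (2004).

\bibitem{Mukai} S.~Mukai, {\em Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}. Nagoya Math. J. {\bf 81} (1981).

\bibitem{Mumford} D.~Mumford, {\em Rational equivalence of $0$-cycles on surfaces}. J. Math. Kyoto Univ. {\bf 9} (1968).

\bibitem{Neeman} A.~Neeman, {\em The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}. Ann. Sci. \'Ecole Norm. Sup. {\bf 25} (1992).

\bibitem{Orlov} D.~Orlov, {\em Smooth and proper noncommutative schemes and gluing of DG categories}. Adv. Math. {\bf 302} (2016).

\bibitem{OSullivan} P.~O'Sullivan, {\em Algebraic cycles on an abelian variety}. J. Reine Angew. Math. {\bf 654} (2011).

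\bibitem{PS} J.~Pascaleff and N.~Sibilla, {\em Fukaya categories of higher-genus surfaces and pants decompositions}. arXiv:2103.03366.

\bibitem{Seidel} P.~Seidel, {\em Some speculations on pairs-of-pants decompositions and Fukaya categories}. arXiv:1004.0906.

\bibitem{Chow} G.~Tabuada, {\em Chow motives versus non-commutative motives}. J. Noncommut. Geom. {\bf 7} (2013).

\bibitem{A1} G.~Tabuada, {\em $\bbA^1$-homotopy theory of noncommutative motives}. J. Noncommut. Geom. {\bf 9} (2015).

\bibitem{TV} G.~Tabuada and M.~Van den Bergh, {\em Noncommutative motives of Azumaya algebras}. J. Inst. Math. Jussieu {\bf 14} (2015).

\end{thebibliography}

\end{document}
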